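\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tom}{\tilde\omega}
\newcommand{\id}{\mathbf 1}
\newcommand{\cM}{\mathcal M}

\title[Long time stability of the Lamb--Chaplygin dipole]{Long time stability of the Lamb--Chaplygin dipole under perturbations of arbitrary sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study planar Euler flows that start close to the Lamb--Chaplygin dipole. Its orbital stability is known for vorticities that are odd with respect to the axis of motion and nonnegative on one side of it. We remove the sign condition and prove stability for all times, with an almost linear estimate. The result covers any finite family of dipoles receding from each other, in either direction. We then remove the symmetry too, and show that a perturbation of size $\delta$ stays small, modulo rigid motions, up to times of order $\delta^{-5/4}/|\log\delta|$. An example shows that in this time the dipole can make many complete turns.
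\end{abstract}

\keywords{Incompressible Euler flow, Lamb--Chaplygin dipole, orbital stability, long time behavior}
\subjclass[2020]{76B47, 76E30, 35Q31}

\maketitle

\section{Introduction}
\label{sec:1}

The subject of this paper is the stability of the best known travelling vortex of an ideal incompressible fluid in the plane. The vorticity $\omega$ and the velocity $u$ of such a fluid obey
\begin{equation}
\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0\;,\qquad u=K*\omega\;,\qquad \omega(\cdot,0)=\omega_0\;,
\end{equation}
where, with $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$,
\begin{equation*}
K(x)=-\nabla^\perp G(x)=\frac{x^\perp}{2\pi|x|^2}\;,\qquad G(x)=-\frac1{2\pi}\log|x|\;.
\end{equation*}
For $\omega_0\in L^1\cap L^\infty$ there is a unique global solution in this class, see, e.g., \cite{MaP94}. Its velocity is bounded and continuous, and its vorticity is carried by a measure preserving flow with $C^1$ trajectories. Hence, for each compactly supported $C^1$ function $g(x,t)$,
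\begin{equation}
\label{weak}
\frac{\rmd}{\rmd t}\int g\,\omega=\int(\partial_tg+u\cdot\nabla g)\,\omega\;,
\end{equation}
and the same identity holds with $|\omega|$ in place of $\omega$.

Let $\Sigma(z|r)$ be the open disk of center $z$ and radius $r$, and let $B=\Sigma(0|1)$. We denote by $J_n$ the Bessel functions and by $k$ the first positive zero of $J_1$. In polar coordinates $(r,\vartheta)$, set
\begin{equation}
\label{lamb}
\Psi=\begin{cases}\dfrac{2J_1(kr)}{k|J_0(k)|}\sin\vartheta & \text{if } r\le1\;,\\[2mm] -(r-r^{-1})\sin\vartheta & \text{if } r\ge1\;,\end{cases}\qquad\quad \omega_L=k^2\Psi\,\id_B\;.
\end{equation}
Then $\Psi=G*\omega_L-x_2$ and $\int x_2\,\omega_L=2\pi$, and $\omega_L(x-te_1)$ solves \eqref{euler}. This is the \textit{Lamb--Chaplygin dipole} \cite{Lam,MvH}. An observer who moves with it sees the steady velocity field
\begin{equation*}
U=-\nabla^\perp\Psi=K*\omega_L-e_1\;.
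\end{equation*}

The variational properties of $\omega_L$ were studied in \cite{Bur}, and a stability theory for vortex pairs was developed in \cite{BLL}. The orbital stability of $\omega_L$ was proved by Abe and Choi \cite{AC} and refined in \cite{ACJ,LSZ}, the last paper giving a quantitative estimate. It has been extended to two mirror dipoles that move apart \cite{CJY} and to trains of dipoles that travel in the same direction \cite{AJY}. It has also been used to produce growth of the vorticity gradient \cite{CJ,JYZ}.

All the nonlinear stability theorems for $\omega_L$ that we know of make two assumptions. The vorticity has to be odd in $x_2$, and it has to be nonnegative for $x_2>0$ (in a quadrant, in the case of \cite{CJY}). The first assumption amounts to studying the flow in a half-plane. The second one is destroyed by arbitrarily small smooth perturbations, and it is natural to ask whether the dipole is stable without it. In the absence of these assumptions we are aware only of results on the linearized equation, see \cite{LSZ,NV} and the numerical study \cite{Pro}.

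The role of the sign is easy to see. The natural Lyapunov functional is
\begin{equation*}
\frac1{2k^2}\int\omega^2-\frac12\int\omega\,(G*\omega)+\int x_2\,\omega\;,
\end{equation*}
and $\omega_L$ is not a critical point of it. The first variation in the direction $w$ equals
\begin{equation}
\label{first}
\int_{|x|>1}x_2\,(1-|x|^{-2})\,w(x)\,\rmd x\;.
\end{equation}
This term is nonnegative under the two assumptions. Otherwise it has no sign, and the conservation laws do not bound it, because a small amount of vorticity far from the axis can carry a large impulse.

We show that the sign condition is unnecessary. An odd perturbation of size $\delta$ in $L^1\cap L^2$, subject only to a very weak bound in $L^\infty$, remains of size at most $C\delta|\log\delta|^{1/2}$ forever, modulo translations. No moment of the perturbation needs to be finite. The same holds for any number of well separated dipoles ordered by their velocities, which may have either sign.

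Without symmetry a new phenomenon appears. A dipole with a small net circulation moves along a large circle, so it can meet again the vorticity that it has left behind. We prove that it stays close to $\omega_L$, modulo rigid motions, until it has turned through a total angle $\delta^{-1/4}/|\log\delta|$. This takes a time of order at least $\delta^{-5/4}/|\log\delta|$, while general continuity estimates reach logarithmic times at best. We do not decide whether stability without symmetry holds for all times.

Our formulation in terms of a reduced system follows the work of Butt\`a and Marchioro \cite{BM} on concentrated vortices, which builds on \cite{MaP93}. They regard one blob as a reduced system driven by the divergence-free field of all the remaining vorticity. By the antisymmetry of $K$, the constants of motion of the isolated blob drift only through the time integral of the Lipschitz constant $D_t$ of that field. This information is coupled, in a bootstrap, with an estimate on the vorticity that leaves the blob. They obtain long time scales when the other vortices recede, so that $D_t$ decays \cite[Section 3]{BM}. Here the blob is the dipole, and the external field is produced by the perturbation and by the dipole's own wake. Since the dipole outruns both, $D_t$ is integrable in time. Two more facts close the argument. A divergence-free field has no first order effect on the energy of the dipole in its own frame, a cancellation akin to that in the toy model of \cite[Section 4]{BM}. Moreover, the $L^1$ norm of the vorticity lost by the dipole is of higher order than its $L^2$ norm.

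Several other ideas are borrowed. The energy-Casimir method is due to Arnold \cite{Arn}. The combination of modulation, localized conservation laws and monotone quantities is modelled on the theory of KdV solitons \cite{MMT}. A Lagrangian account of the exchanges between Lamb dipoles appears in \cite{AJY}. The stream function in the moving frame is used as a slowly varying coordinate in \cite{Mey}. A further Casimir is used to fix degenerate modes in \cite{CG}. The spectral computation in Lemma \ref{lem:coer} is classical, see \cite{AKL}, and closely related ones underlie \cite{LSZ,NV}.

The paper is organized as follows. Section \ref{sec:2} contains the analysis of the reduced system and the theorem on odd flows. Section \ref{sec:3} treats perturbations without symmetry, and Section \ref{sec:4} gives the example of circular motion.

\section{Stability for all times without the sign condition}
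\label{sec:2}

We write $\|g\|=\|g\|_{L^1}+\|g\|_{L^2}$. Fix $N\ge1$, radii $a_1,\dots,a_N>0$, and nonzero velocities $V_1<\dots<V_N$. The dipole of radius $a_i$ and velocity $V_ie_1$ is
\begin{equation*}
\omega^i(x)=\frac{V_i}{a_i}\,\omega_L\Big(\frac x{a_i}\Big)\;.
\end{equation*}

\begin{theorem}
\label{thm:1}
There are $\delta_0,C>0$, depending only on the $a_i$ and the $V_i$, with the following property. Let $\delta\in(0,\delta_0)$, let $p_1^0,\dots,p_N^0\in\R$ satisfy $p^0_{i+1}-p^0_i\ge1/\delta$, and let $\omega_0$ be odd in $x_2$, with
\begin{equation*}
\Big\|\omega_0-\sum_{i=1}^N\omega^i(\cdot-p_i^0e_1)\Big\|\le\delta\;,\qquad \|\omega_0\|_{L^\infty}\le\frac1\delta\;.
\end{equation*}
Then there are $C^1$ functions $p_i(t)$, with $|p_i(0)-p_i^0|\le C\delta$, such that for all $t\ge0$,
\begin{equation}
\label{main1}
\Big\|\omega(\cdot,t)-\sum_{i=1}^N\omega^i(\cdot-p_i(t)e_1)\Big\|\le C\delta|\log\delta|^{1/2}\;,\qquad |\dot p_i(t)-V_i|\le C\delta|\log\delta|\;.
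\end{equation}
\end{theorem}

For $N=1$ this is the orbital stability of the dipole in the half-plane, for perturbations of any sign. The setting differs from that of \cite{AC} in two further respects. We use the weak $L^\infty$ bound above, and we neither assume nor control the $L^1$ norm of the perturbation with weight $|x_2|$.

The proof has three parts. We first study one dipole in the field of the surrounding vorticity, assuming no symmetry. We then give three estimates on that vorticity. Finally we combine the two in a bootstrap.

\textit{Constants.} The letters $C,c$ denote positive constants that may change from line to line. They never depend on time or on the parameters $\delta,\eps,\eta,m$, and the same goes for the constants implicit in $O(\cdot)$.

\subsection{The reduced system}
\label{sec:2.1}

Let $\omega$ be a solution of \eqref{euler} with $\omega_0\in L^1\cap L^\infty$, and let $R_\theta$ be the rotation by the angle $\theta$. A \textit{frame} is a $C^1$ function $t\mapsto(X(t),\theta(t))\in\R^2\times\R$. Given a frame, we set
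\begin{equation*}
\tom(y,t)=\omega(X(t)+R_{\theta(t)}y,t)\;,\qquad w=\tom-\omega_L\;.
\end{equation*}
The function $\tom$ is transported by the divergence-free field
\begin{equation}
\label{v}
v=K*\tom-R_{-\theta}\dot X-\dot\theta\,y^\perp=U+K*w-(R_{-\theta}\dot X-e_1)-\dot\theta\,y^\perp\;.
\end{equation}
Fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ for $|y|\le3$ and to $0$ for $|y|\ge4$. We call the frame \textit{adapted} if at each time
\begin{equation}
\label{adapt}
\int\chi\,h\,\tom=0\qquad\text{for } h=y_1,\ y_1y_2,\ |y|^2\;.
\end{equation}

Adapted frames exist near $\omega_L$. Indeed, for $g\in L^1$ the three integrals $\int\chi h\,g(X+R_\theta\,\cdot)$ are smooth functions of $(X,\theta)$, as a change of variables shows. For $g=\omega_L$ they vanish at the origin, where their differential is
\begin{equation}
\label{diff}
(X,\theta)\mapsto\Big(-\int(X+\theta y^\perp)\cdot\nabla h\;\omega_L\Big)_h=(2\pi\theta,-2\pi X_1,-4\pi X_2)\;.
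\end{equation}
Hence, if $\|g-\omega_L\|_{L^1(\Sigma(0|5))}$ is small, they have a unique common zero near the origin, and this zero is bounded by a constant times that norm. If $g$ is odd in $x_2$, the first and third integrals vanish whenever $X_2=\theta=0$, so the zero has $X_2=\theta=0$. By \eqref{weak} and the implicit function theorem, an adapted frame has a unique $C^1$ continuation as long as $\|w\|_{L^1(\Sigma(0|5))}$ stays small.

We split the vorticity into the \textit{core} $\omega^c=\chi\tom=\omega_L+\chi w$ and the rest. Accordingly,
\begin{equation}
\label{v2}
v=K*\omega^c+F+b-\dot\theta\,y^\perp\;,
\end{equation}
where the divergence-free external field $F$ and the vector $b=b(t)$ are
\begin{align*}
F(y,t)&=\int[K(y-z)-K(-z)]\,(1-\chi(z))\,\tom(z,t)\,\rmd z\;,\\
b(t)&=\int K(-z)\,(1-\chi(z))\,\tom(z,t)\,\rmd z-R_{-\theta}\dot X\;.
\end{align*}
The Lipschitz constant of $F$ on $B$ is bounded by a multiple of
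\begin{equation*}
D_t=\int_{|y|\ge3}\frac{|\tom(y,t)|}{|y|^2}\,\rmd y\;.
\end{equation*}
We also set
\begin{equation*}
f_t=w(\cdot,t)\,\id_B\;,\qquad Z_t=\int_B\tom(y,t)^2\,\rmd y\;,
\end{equation*}
and we denote by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2$.

\begin{theorem}
\label{thm:2}
There is $\eta_0>0$ such that the following holds. Consider an adapted frame on $[0,T]$. Suppose that, for some $\eta\in(0,\eta_0]$, some $m\ge0$, and all $t\in[0,T]$,
\begin{equation}
\label{H}
\sup_{|y|\le5}\int\frac{|w(z,t)|}{|y-z|}\,\rmd z\le\eta\;,\qquad \int_{1<|y|<4}|\tom(y,t)|\,\rmd y\le m\;.
\end{equation}
Let $\cM=m+\int_0^TD_t\,\rmd t$. Then, for all $t\in[0,T]$,
\begin{equation}
\label{red}
c\|f_t\|_{L^2}^2+Z_0-Z_t\le C\Big(\|f_0\|_{L^2}^2+\eta\cM+\cM^2+\langle f_t,1\rangle^2+\langle f_t,|\omega_L|\rangle^2\Big)\;.
\end{equation}
\end{theorem}

The proof is given at the end of this subsection, after four lemmas. In the first three we assume the hypotheses of the theorem, with $\eta_0$ small.

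Taking $y=0$ in \eqref{H} gives $\|w\|_{L^1(\Sigma(0|5))}\le5\eta$. Thus the circulation and the impulse of the core satisfy
\begin{equation}
\label{GP}
\Gamma:=\int\omega^c=O(\eta)\;,\qquad P:=\int y_2\,\omega^c=2\pi+O(\eta)\;.
\end{equation}
From the identity $|K(y-z)-K(-z)|=|y|/(2\pi|z||y-z|)$ we get
\begin{equation}
\label{F}
\sup_B|F|\le CD_t\;,\qquad \int|F|\,|\chi w|\le C\eta D_t\;.
\end{equation}
For the second bound we integrate first in $y$. If $3\le|z|\le5$ we use \eqref{H}, and if $|z|\ge5$ we use that $|y-z|\ge|z|/5$ on the support of $\chi$.

\begin{lemma}
\label{lem:frame}
On $[0,T]$ we have
\begin{equation}
\label{rough}
|R_{-\theta}\dot X-e_1|+|\dot\theta|+|b+e_1|+\sup_{|y|\le4}|v-U|\le C_1\eta
\end{equation}
for an absolute constant $C_1$. Moreover,
\begin{equation}
\label{fine}
b_2=O(D_t)\;,\qquad \dot P=O(D_t)\;,\qquad \dot\theta=\frac{\Gamma}{2\pi}\,(1+O(\eta))+O(D_t)\;.
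\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{adapt} gives $\int v\cdot\nabla(\chi h)\,\tom=0$. Since $\omega_L$ is steady for $U$, we have $\int U\cdot\nabla(\chi h)\,\omega_L=0$. Hence, by \eqref{v} and \eqref{H},
\begin{equation*}
\int(R_{-\theta}\dot X-e_1+\dot\theta\,y^\perp)\cdot\nabla(\chi h)\,\tom=O(\eta)
\end{equation*}
for the three functions $h$ in \eqref{adapt}. Up to sign, the matrix of this linear system differs by $O(\eta)$ from the invertible matrix in \eqref{diff}. This bounds the first two terms in \eqref{rough}. The other two are then bounded by \eqref{H}.

Now let $h$ be one of $y_1$, $y_2$, $|y|^2$. As $K$ is odd and $K(y)\cdot y=0$, we have $\int(K*\omega^c)\cdot\nabla h\;\omega^c=0$. The integral $\int h\,v\cdot\nabla\chi\,\tom$ is $O(D_t)$. By \eqref{v2} and \eqref{F} it follows that
\begin{equation*}
\frac{\rmd}{\rmd t}\int h\,\omega^c=\int(b-\dot\theta\,y^\perp)\cdot\nabla h\;\omega^c+O(D_t)\;.
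\end{equation*}
In view of \eqref{adapt}, the three choices of $h$ give
\begin{equation*}
0=b_1\Gamma+\dot\theta P+O(D_t)\;,\qquad \dot P=b_2\Gamma+O(D_t)\;,\qquad 0=2b_2P+O(D_t)\;.
\end{equation*}
Together with \eqref{GP} and \eqref{rough}, these imply \eqref{fine}.
\end{proof}

The quantity $D_t$ does not see the vorticity in $1<|y|<3$. Some of it may stay near $\partial B$ forever, because the perturbation displaces the separatrix. The next lemma says that the vorticity outside a thin layer around $\{\Psi=0\}$ is swept away. Let
\begin{equation*}
\rho=328\cdot41\,C_1\eta\;,\qquad S=\{y\colon 1<|y|<3,\ |\Psi(y)|\ge\rho\}\;.
\end{equation*}

\begin{lemma}
\label{lem:sweep}
We have $\displaystyle\int_0^T\!\!\int_S|U|\,|\tom|\,\rmd y\,\rmd t\le C\cM$.
\end{lemma}

\begin{proof}
For $r=|y|\ge1$,
\begin{equation}
\label{U}
U_1=-1+\frac1{r^2}-\frac{2y_2^2}{r^4}\le0\;,\qquad U_2=\frac{2y_1y_2}{r^4}\;,\qquad |U+e_1|=\frac1{r^2}\;.
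\end{equation}
With $\zeta=y_1+iy_2$ we have $|U|=|\zeta^2-1|/r^2$. Both $|y_2|$ and $r^2-1$ are at most $|\zeta^2-1|$, so that
\begin{equation}
\label{PsiU}
|\Psi|=|y_2|\,\frac{r^2-1}{r^2}\le r^2|U|^2\;.
\end{equation}
On the set $\{1\le r\le4,\ y_2\ne0\}$ define $\pi_0(y)=21-y_1(5-|y_2|)$. Then $1\le\pi_0\le41$, $|\nabla\pi_0|\le9$, and
\begin{equation*}
U\cdot\nabla\pi_0=(5-|y_2|)\,|U_1|+|y_1|\,|U_2|\ge\tfrac12|U|\;.
\end{equation*}
The inequality is clear if $|y_1|\ge1/2$. If $|y_1|<1/2$, then $|y_2|\ge|y_1|$, and $|U_1|\ge|U_2|$ by \eqref{U}.

Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,1/2]$ and $\beta=1$ on $[1,\infty)$. We use the test function
\begin{equation*}
g=\chi\,\pi_0\,\beta\big(\pi_0|\Psi|/\rho\big)\,\id_{\{r>1\}}\;.
\end{equation*}
On its support $|\Psi|\ge\rho/82$. In particular $g$ vanishes near $\partial B$ and near the axis, so it is smooth. By \eqref{PsiU}, $|U|\ge c\sqrt\eta$ on the support. Recalling \eqref{rough}, $U\cdot\nabla\Psi=0$ and $|\nabla\Psi|=|U|$, we find there
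\begin{gather*}
v\cdot\nabla\pi_0\ge\tfrac12|U|-9C_1\eta\ge\tfrac14|U|\;,\\
v\cdot\nabla(\pi_0|\Psi|)\ge|U|\Big(\frac{\rho}{328}-41C_1\eta\Big)=0\;.
\end{gather*}
The factors $\chi$ and $\beta$ equal $1$ on $S$. Therefore
\begin{equation*}
v\cdot\nabla g\ge\tfrac14|U|\,\id_S-C\,\id_{\{3\le r\le4\}}\;.
\end{equation*}
We integrate $\frac{\rmd}{\rmd t}\int g|\tom|=\int v\cdot\nabla g\,|\tom|$ over $[0,T]$. The lemma follows because $0\le\int g|\tom|\le41m$.
\end{proof}

We can now estimate the drift of the energy. For $f\in L^2(B)$, extended by zero, let
\begin{equation*}
Q(f)=\|f\|_{L^2}^2-k^2\langle f,G*f\rangle\;.
\end{equation*}

\begin{lemma}
\label{lem:energy}
For all $t\in[0,T]$ we have $|Q(f_t)-Q(f_0)+Z_0-Z_t|\le C\eta\cM$.
\end{lemma}

\begin{proof}
Define
\begin{equation*}
H=\tfrac12\langle\omega^c,G*\omega^c\rangle-P\;,\qquad \phi=G*(\chi w)\;,\qquad \Psi^c=G*\omega^c-y_2=\Psi+\phi\;.
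\end{equation*}
Since $|G(y)|\le C/|y|$ for $|y|\le8$, \eqref{H} gives $|\phi|+|\nabla\phi|\le C\eta$ for $|y|\le4$. We have $\dot H=\int v\cdot\nabla(\chi\Psi^c)\,\tom$, as is seen by mollifying $G$ and passing to the limit, $\tom$ being bounded. By \eqref{v2},
\begin{equation*}
v=-\nabla^\perp\Psi^c+(b+e_1-\dot\theta\,y^\perp)+F\;,
\end{equation*}
and the first summand is orthogonal to $\nabla\Psi^c$. Hence $\dot H=H_1+H_2+H_3$, with
\begin{gather*}
H_1=\int\Psi^c\,v\cdot\nabla\chi\;\tom\;,\qquad H_2=\int(b+e_1-\dot\theta\,y^\perp)\cdot\nabla\Psi^c\;\omega^c\;,\\
H_3=\int F\cdot\nabla\Psi^c\;\omega^c\;.
\end{gather*}

The part $G*\omega^c$ of $\Psi^c$ does not contribute to $H_2$, because $G(y-z)$ is invariant under rigid motions. By \eqref{adapt}, \eqref{GP} and \eqref{fine},
\begin{equation*}
H_2=-b_2\Gamma+\dot\theta\int y_1\,\omega^c=-b_2\Gamma=O(\eta D_t)\;.
\end{equation*}
Next,
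\begin{equation*}
H_3=\frac{k^2}2\int_BF\cdot\nabla(\Psi^2)+\int F\cdot\nabla\phi\;\omega_L+\int F\cdot\nabla\Psi^c\;\chi w\;.
\end{equation*}
The first integral vanishes, since $F$ is divergence-free and $\Psi=0$ on $\partial B$. The other two are $O(\eta D_t)$ by \eqref{F}.

The flux $H_1$ is only $O(D_t)$. We cancel it with a truncated version of \eqref{first}. Choose a smooth function $\tau$ with $\tau=0$ on $[-\rho,\rho]$, $0\le\tau'\le1$, and $|\tau(s)-s|\le2\rho$ for all $s$. The function $\Psi_\rho=\tau(\Psi)\id_{\{|y|>1\}}$ is smooth, and $U\cdot\nabla\Psi_\rho=0$. Thus
\begin{equation*}
\frac{\rmd}{\rmd t}\int\chi\Psi_\rho\,\tom=\int\Psi_\rho\,v\cdot\nabla\chi\;\tom+\int\chi\,(v-U)\cdot\nabla\Psi_\rho\;\tom\;.
\end{equation*}
The first term is $H_1+O(\eta D_t)$, because $\Psi^c-\Psi_\rho=O(\eta)$ on the support of $\nabla\chi$. In the second one, $\chi|\nabla\Psi_\rho|\le|U|\id_S+C\id_{\{3\le|y|\le4\}}$. So $\tilde H=H-\int\chi\Psi_\rho\,\tom$ satisfies
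\begin{equation*}
\Big|\frac{\rmd\tilde H}{\rmd t}\Big|\le C\eta\Big(D_t+\int_S|U|\,|\tom|\Big)\;,
\end{equation*}
and Lemma \ref{lem:sweep} gives $|\tilde H(t)-\tilde H(0)|\le C\eta\cM$.

It remains to identify $\tilde H$. Let $H_L$ be the value of $H$ for $w=0$. Then
\begin{align*}
\tilde H&=H_L+\langle\Psi,f_t\rangle+\int_{|y|>1}\chi\,(\Psi-\Psi_\rho)\,\tom+\tfrac12\langle\chi w,G*(\chi w)\rangle\\
&=H_L+\langle\Psi,f_t\rangle+\tfrac12\langle f_t,G*f_t\rangle+O(\eta m)\;.
\end{align*}
Here we used that $\|\chi w-f_t\|_{L^1}\le m$ and that $|G*(\chi w+f_t)|\le C\eta$ for $|y|\le4$. By \eqref{lamb}, $Z_t=\|\omega_L\|_{L^2}^2+2k^2\langle\Psi,f_t\rangle+\|f_t\|_{L^2}^2$. Hence $2k^2\tilde H$ equals $Z_t-Q(f_t)+O(\eta m)$ plus a constant, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:coer}
Let $\mathcal H=\{1,\,y_1,\,y_2,\,y_1y_2,\,|y|^2,\,|\omega_L|\}$. For all $f\in L^2(B)$,
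\begin{equation*}
Q(f)\ge c\|f\|_{L^2}^2-C\sum_{h\in\mathcal H}\langle f,h\rangle^2\;.
\end{equation*}
\end{lemma}

\begin{proof}
The form $Q$ is a compact perturbation of $\|f\|_{L^2}^2$. It is therefore enough to prove that $Q(f)>0$ for each $f\ne0$ orthogonal to $\mathcal H$. Indeed, $Q$ is then coercive on $\mathcal H^\perp$, and the general case follows by orthogonal decomposition.

Consider the compression of $f\mapsto G*f$ to the functions of $L^2(B)$ with zero mean. It is compact and positive, and it commutes with rotations. An eigenfunction with eigenvalue $\lambda^{-2}$ satisfies $G*f=\lambda^{-2}f+\mathrm{const}$ in $B$, whence $-\Delta f=\lambda^2f$. In the angular mode $n$ its radial part is thus $J_n(\lambda r)$. For $n=0$, the condition of zero mean reads $J_1(\lambda)=0$. For $n\ge1$ the constant is zero, and $G*f$ is of class $C^1$ with radial part proportional to $r^{-n}$ outside $B$. This gives
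\begin{equation*}
0=\lambda J_n'(\lambda)+nJ_n(\lambda)=\lambda J_{n-1}(\lambda)\;.
\end{equation*}
On such an eigenfunction, $Q$ has the sign of $\lambda-k$. The positive zeros $j_{n,l}$ of $J_n$ interlace, so $j_{0,1}<k=j_{1,1}<j_{0,2}$ and $k<j_{n,1}$ for $n\ge2$. Consequently $Q\ge0$ on the functions with zero mean and no component in the mode $n=1$, and among these it can vanish only on
\begin{equation}
\label{ker}
f=\alpha_0J_0(kr)+J_2(kr)(\alpha_1\sin2\vartheta+\alpha_2\cos2\vartheta)\;.
\end{equation}

On the functions $g(r)\sin\vartheta$, the form $Q$ has at most one nonpositive eigenvalue. By \eqref{lamb}, its bilinear form satisfies $Q(\omega_L,f)=-k^2\langle y_2,f\rangle$, and in particular $Q(\omega_L)=-2\pi k^2<0$. If a nonzero $f$ of this type had $\langle y_2,f\rangle=0$ and $Q(f)\le0$, then $Q$ would be nonpositive on the plane spanned by $f$ and $\omega_L$, which is impossible. By rotation, the same holds for the functions $g(r)\cos\vartheta$ orthogonal to $y_1$.

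Hence $Q\ge0$ on $\mathcal H^\perp$, and $Q(f)=0$ forces \eqref{ker}. Note that $J_2>0$ on $(0,k]$. Since $\int_0^1r^3J_0(kr)\,\rmd r=-2J_2(k)/k^2\ne0$, orthogonality to $|y|^2$ gives $\alpha_0=0$. Orthogonality to $y_1y_2$ gives $\alpha_1=0$. Finally,
\begin{equation*}
\int_0^1rJ_1(kr)J_2(kr)\,\rmd r>0\;,\qquad \int_0^{2\pi}|\sin\vartheta|\cos2\vartheta\,\rmd\vartheta=-\frac43\;,
\end{equation*}
so orthogonality to $|\omega_L|$ gives $\alpha_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By \eqref{adapt} and \eqref{H}, $\langle f_t,h\rangle=O(m)$ for $h=y_1$, $y_1y_2$, $|y|^2$. Moreover $\langle f_t,y_2\rangle=P(t)-2\pi+O(m)$, so \eqref{fine} gives $\langle f_t,y_2\rangle=\langle f_0,y_2\rangle+O(\cM)$. By Lemma \ref{lem:energy},
\begin{equation*}
Q(f_t)+Z_0-Z_t\le C\|f_0\|_{L^2}^2+C\eta\cM\;.
\end{equation*}
We obtain \eqref{red} by bounding $Q(f_t)$ from below with Lemma \ref{lem:coer}.
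\end{proof}

\subsection{The vorticity outside the dipole}
\label{sec:2.2}

To apply Theorem \ref{thm:2} we need bounds on $\eta$, $m$ and $\int D_t\,\rmd t$. From now on $L=|\log\delta|$, with $\delta$ small.

The bound on $\eta$ is elementary. If $\eps\ge\delta$, $\|W\|\le C\eps$ and $\|W\|_{L^\infty}\le C/\delta$, then
\begin{equation}
\label{pot}
\sup_{x\in\R^2}\int\frac{|W(z)|}{|x-z|}\,\rmd z\le C\eps L^{1/2}\;.
\end{equation}
To see this, use the $L^\infty$ norm where $|x-z|<\delta^2$, the $L^2$ norm where $\delta^2\le|x-z|\le1$, and the $L^1$ norm elsewhere.

The next lemma will be applied to the set of particles that have left the dipole. What matters is that the exponent $4/3$ is larger than one.

\begin{lemma}
\label{lem:leak}
Let $\eps>0$ be small. If $E\subset B$ is measurable, $\|g-\omega_L\|_{L^2(B)}\le\eps$ and $\|g\|_{L^2(E)}\le\eps$, then
\begin{equation*}
\int_E|g|\le C\eps^{4/3}|\log\eps|^{1/3}\;.
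\end{equation*}
\end{lemma}

\begin{proof}
In $B$ we have $|\omega_L|\ge c\,r(1-r)|\sin\vartheta|$. Hence, for small $\lambda$, the area of $\{y\in B\colon|\omega_L|\le\lambda\}$ is at most
\begin{equation*}
C\int_0^1\min\Big\{1,\frac{\lambda}{r(1-r)}\Big\}\,r\,\rmd r\le C\lambda|\log\lambda|\;.
\end{equation*}
Since $\|\omega_L\|_{L^2(E)}\le2\eps$, Chebyshev's inequality gives $|E|\le C\lambda|\log\lambda|+4\eps^2/\lambda^2$. With $\lambda=\eps^{2/3}|\log\eps|^{-1/3}$ we get $|E|\le C\eps^{2/3}|\log\eps|^{2/3}$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

The last lemma expresses the fact that the dipole outruns the surrounding fluid. Let
\begin{equation*}
q_\pm(y)=\pm y_1+|y_2|-2\;,\qquad \Phi=\arctan(\max\{q_-,0\})-\arctan(\max\{q_+,0\})\;.
\end{equation*}
The function $\Phi$ is bounded and Lipschitz, and it vanishes for $|y|\le\sqrt2$.

\begin{lemma}
\label{lem:out}
Let $y(t)$ be a $C^1$ curve. At almost every time at which either $|y|<\sqrt2$ or $|\dot y+e_1|\le2/3$,
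\begin{equation*}
\frac{\rmd}{\rmd t}\Phi(y(t))\ge\frac{c}{|y|^2}\,\id_{\{|y|\ge3\}}\;.
\end{equation*}
\end{lemma}

\begin{proof}
In the first case both sides vanish. In the second case,
\begin{equation*}
\dot y_1+|\dot y_2|\le-1+\frac{2\sqrt2}3=:-c_0<0\;,
\end{equation*}
so $q_+$ decreases and $q_-$ increases along the curve at rate at least $c_0$. Both terms of $\Phi$ thus have a nonnegative derivative. If $|y|\ge3$, the larger of $q_\pm$ lies in $[1,\sqrt2|y|]$, and its term contributes at least $c_0/(1+2|y|^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
\label{sec:2.3}

In this subsection the constants may depend on the $a_i$ and the $V_i$. To study the $i$-th dipole we use the variable $y=\mathrm{sgn}(V_i)(x-p_i(t)e_1)/a_i$, and we multiply the time by $|V_i|/a_i$ and the vorticity by $a_i/|V_i|$. By the symmetries of \eqref{euler}, this turns $\omega^i$ into $\omega_L$ and puts us in the setting of Subsection \ref{sec:2.1}. We call this the $i$-th frame. The solution stays odd in $x_2$, so adapted frames only translate along the axis. We define $p_i(t)$ by requiring that the $i$-th frame be adapted. Let
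\begin{equation*}
W=\omega-\sum_{i=1}^N\omega^i(\cdot-p_i(t)e_1)\;,\qquad B_i(t)=\Sigma(p_i(t)e_1|a_i)\;.
\end{equation*}
We have $|p_i(0)-p_i^0|\le C\delta$. Since $\omega_L$ is Lipschitz, $\|W(\cdot,0)\|\le C\delta$.

Let $E_i(t)$ be the set of points of $B_i(0)$ whose trajectories are outside $B_i(t)$ at time $t$. Let $E_i'(t)$ be the set of points outside $B_i(0)$ whose trajectories are in $B_i(t)$ at time $t$. The enstrophy lost and gained by the $i$-th disk is
\begin{equation*}
\ell_i(t)=\int_{E_i(t)}\omega_0^2\;,\qquad \ell_i'(t)=\int_{E_i'(t)}\omega_0^2\;.
\end{equation*}
We shall control the continuous function $e(t)\ge0$ defined by
\begin{equation*}
e(t)^2=\sum_{i=1}^N\Big(\|W(\cdot,t)\|_{L^2(B_i(t))}^2+\ell_i(t)\Big)\;.
\end{equation*}
Set $\eps=A\delta L^{1/2}$, where $A\ge1$ will be chosen large, and then $\delta_0$ small depending on $A$. The constants below do not depend on $A$. Let $T$ be such that the $N$ frames exist on $[0,T]$ and
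\begin{equation}
\label{boot}
e(t)\le\eps\;,\qquad p_{i+1}(t)-p_i(t)\ge\frac1{2\delta}\qquad\forall\,t\in[0,T]\;.
\end{equation}
Both inequalities are strict at $t=0$. We show that they improve on $[0,T]$.

\smallskip
\textit{Step 1: the hypotheses of Theorem \ref{thm:2}.} Call a particle \textit{stray} at time $t$ if it starts outside all the disks or in one of the sets $E_i(t)$. By Lemma \ref{lem:leak}, the integral of $|\omega_0|$ over the stray particles is at most
\begin{equation}
\label{stray}
C\delta+C\eps^{4/3}L^{1/3}\le C\delta\;.
\end{equation}
The integral of $\omega_0^2$ over them is at most $C\eps^2$. Every particle that is outside all the disks at time $t$ is stray, so
\begin{equation}
\label{W}
\|W(\cdot,t)\|\le C\eps\;.
\end{equation}
In the $i$-th frame, the other dipoles contribute at most $C\delta$ to the first integral in \eqref{H}. By \eqref{pot} and \eqref{stray}, the bounds \eqref{H} hold in each frame with
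\begin{equation*}
\eta=C\eps L^{1/2}\;,\qquad m=C\delta\;.
\end{equation*}
Lemma \ref{lem:frame} gives $|\dot p_i-V_i|\le C\eta$. As the velocities are ordered,
\begin{equation}
\label{gap}
p_{i+1}(t)-p_i(t)\ge\frac3{4\delta}+ct\;.
\end{equation}

\smallskip
\textit{Step 2: the integral of $D_t$.} We work in the $i$-th frame, and we denote by $Y_j(t)$, $j\ne i$, the centers of the other dipoles. They lie on the axis. By \eqref{pot} and \eqref{rough}, the velocity of a particle at any point of the plane is
\begin{equation*}
\dot y=U(y)+O(\eta)+\sum_{j\ne i}O\big((1+|y-Y_j|)^{-2}\big)\;.
\end{equation*}
By \eqref{U}, there is a constant $R_0$ such that
\begin{equation}
\label{back}
|\dot y+e_1|\le\frac23\qquad\text{if }|y|\ge\sqrt2\text{ and }y\notin\bigcup_{j\ne i}\Sigma(Y_j|R_0)\;.
\end{equation}
In $\Sigma(Y_j|R_0)$ one of $q_\pm$ is negative and the other exceeds $|Y_j|/2$, so there $|\frac{\rmd}{\rmd t}\Phi(y)|\le C|Y_j|^{-2}$ and $|y|^{-2}\le C|Y_j|^{-2}$. By \eqref{gap}, the time integral of $|Y_j|^{-2}$ is at most $C\delta$. Lemma \ref{lem:out} then shows that, along every trajectory,
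\begin{equation}
\label{traj}
c\int|y(t)|^{-2}\,\id_{\{|y(t)|\ge3\}}\,\rmd t\le\Delta\Phi+C\delta\;.
\end{equation}
Here the integral is over the whole time interval, and $\Delta\Phi$ is the increment of $\Phi$ over it.

For a particle that is stray at time $T$ we use $|\Delta\Phi|\le\pi$. Any other particle starts and ends in the same disk, say the $j$-th. Then $\Delta\Phi=0$ if $j=i$, while $\Delta\Phi=O(\delta)$ if $j\ne i$, because on that disk $\Phi$ is within $O(1/|Y_j|)$ of a fixed one of the values $\pm\pi/2$. We integrate \eqref{traj} against $|\omega_0|$ and use \eqref{stray}. This gives $\int D_t\,\rmd t\le C\delta$, so $\cM\le C\delta$ in each frame.

\smallskip
\textit{Step 3: conclusion.} By oddness, $\langle f_t,1\rangle=\langle f_t,|\omega_L|\rangle=0$. In the $i$-th frame, $Z_0-Z_t$ is a fixed positive multiple of $\ell_i-\ell_i'$. Theorem \ref{thm:2} therefore gives
\begin{equation}
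\label{each}
c\|W\|_{L^2(B_i(t))}^2+\ell_i(t)\le\ell_i'(t)+C(\delta^2+\eta\delta)\le\ell_i'(t)+\frac{C\eps^2}A\;.
\end{equation}
By \eqref{back}, in the $i$-th frame no particle leaves the half-plane $\{y_1<-2\}$. At time zero this half-plane contains all the disks $B_j(0)$ with $V_j/V_i<1$. The particles of these disks never enter the $i$-th one, and so
\begin{equation*}
\ell_i'(t)\le C\delta^2+\sum_{j\colon V_j/V_i>1}\ell_j(t)\;.
\end{equation*}
We insert this in \eqref{each} and argue by induction, in decreasing order of $|V_i|$. The result is $e(t)^2\le C\eps^2/A$. We fix $A$ so large that this gives $e(t)\le\eps/2$.

Together with \eqref{gap}, this improves \eqref{boot}, and by \eqref{W} the frames can be continued beyond $T$. Hence \eqref{boot} holds for all $t\ge0$, and \eqref{main1} follows from Step 1.
\qed

\section{Stability without symmetry on power-law time scales}
\label{sec:3}

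We now consider one dipole and an arbitrary perturbation. The direction of motion is no longer fixed, and Lemma \ref{lem:out} can be used only while it varies little. The size of the perturbation is then controlled by the total angle through which the dipole has turned.

\begin{theorem}
\label{thm:3}
There are absolute constants $\delta_0,c,C>0$ with the following property. Let $\delta\in(0,\delta_0)$, $\|\omega_0-\omega_L\|\le\delta$ and $\|\omega_0\|_{L^\infty}\le1/\delta$. Then there are $T_*\in(0,\infty]$ and an adapted frame on $[0,T_*)$, with $|X(0)|+|\theta(0)|\le C\delta$, such that the following hold, where $\Theta(t)=\int_0^t|\dot\theta|$.
\begin{itemize}
\item[(i)] For all $t<T_*$,
\begin{align*}
\|\omega(X(t)+R_{\theta(t)}\,\cdot\,,t)-\omega_L\|&\le C\delta\,(1+\Theta(t))\,|\log\delta|^{1/2}\;,\\
|\dot X(t)-R_{\theta(t)}e_1|&\le C\delta\,(1+\Theta(t))\,|\log\delta|\;.
\end{align*}
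\item[(ii)] $T_*$ is the first time at which $\Theta$ reaches $\delta^{-1/4}/|\log\delta|$, and $T_*=\infty$ if this never happens.
\item[(iii)] $\Theta(t)\le C\delta(1+t)$ for all $t<T_*$. Consequently,
\begin{equation*}
T_*\ge\frac{c\,\delta^{-5/4}}{|\log\delta|}\;.
\end{equation*}
\end{itemize}
\end{theorem}

In particular, up to time $T_*$ the solution stays within $C\delta^{3/4}$ of a rigidly moved copy of $\omega_L$.

\begin{proof}
We take the adapted frame that starts near the identity, so that $\|w(\cdot,0)\|\le C\delta$. Fix $n\in[1,1+\delta^{-1/4}/L]$ and set
\begin{equation*}
\eps=A\delta nL^{1/2}\le2A\delta^{3/4}L^{-1/2}\;.
\end{equation*}
As before, $A$ is large, $\delta_0$ is small depending on $A$, and the constants do not depend on $A$. Suppose that the frame exists on $[0,T]$, that $1+\Theta(T)\le n$, and that $\|w\|_{L^2}\le\eps$ on $[0,T]$. We claim that then $\|w\|_{L^2}\le\eps/2$ on $[0,T]$.

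We apply Lemma \ref{lem:leak} to $g=\tom(\cdot,0)$ and to the set of points of $B$ whose trajectories are outside $B$ at time $t$. This gives
\begin{equation}
\label{mass}
\int_{|y|>1}|\tom(y,t)|\,\rmd y\le\int_{|y|>1}|\tom(y,0)|\,\rmd y+CA^{4/3}\delta L^{-1/3}\le C\delta\;.
\end{equation}
Thus $\|w\|\le C\eps$, and by \eqref{pot} the bounds \eqref{H} hold with $\eta=C\eps L^{1/2}$ and $m=C\delta$. The total circulation is conserved and is at most $\delta$ in modulus. By \eqref{mass} and \eqref{fine} we get
\begin{equation}
\label{turn}
|\Gamma|+|\langle f_t,1\rangle|\le C\delta\;,\qquad |\dot\theta|\le C(\delta+D_t)\;.
\end{equation}

Divide $[0,T]$ into at most $1+10\,\Theta(T)$ intervals, on each of which $\theta$ varies by at most $1/10$. On one of them, with left endpoint $t_0$, we use the nonrotating coordinates $y'=R_{-\theta(t_0)}(x-X(t))$, for which $|y'|=|y|$. By \eqref{pot} and \eqref{rough}, a particle at any point of the plane has velocity
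\begin{equation*}
\dot y'=R_{\theta(t)-\theta(t_0)}\,\big(U(y)+O(\eta)\big)\;.
\end{equation*}
If $|y'|\ge\sqrt2$, then \eqref{U} gives $|\dot y'+e_1|\le\frac12+\frac1{10}+C\eta\le\frac23$. So Lemma \ref{lem:out} applies to all the trajectories. Since $\Phi$ vanishes on $B$, \eqref{mass} shows that the integral of $\Phi(y')$ against $|\omega|$ is $O(\delta)$ at both endpoints. Hence the integral of $D_t$ over the interval is at most $C\delta$. Summing over the intervals,
\begin{equation}
\label{D}
\int_0^TD_t\,\rmd t\le C\delta\,(1+\Theta(T))\;,\qquad \cM\le C\delta n\;.
\end{equation}

The integral $\int\omega|\omega|$ is conserved, and for real $a,s$ we have
\begin{equation*}
\big|(a+s)|a+s|-a|a|-2|a|s\big|\le s^2\;.
\end{equation*}
Taking $a=\omega_L$ and $s=w$ at the times $0$ and $t$, we get $|\langle f_t,|\omega_L|\rangle|\le C\delta+\eps^2$. The conservation of $\int\omega^2$ gives
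\begin{equation*}
Z_0-Z_t\ge\int_{|y|>1}w(y,t)^2\,\rmd y-C\delta^2\;.
\end{equation*}
Theorem \ref{thm:2} now yields
\begin{equation*}
\|w(\cdot,t)\|_{L^2}^2\le C\big(\eta\delta n+\delta^2n^2+\eps^4\big)\le C\Big(\frac1A+\eps^2\Big)\eps^2\;.
\end{equation*}
This proves the claim if $A$ is a large absolute constant and $\delta_0$ is small.

By continuity, the frame exists and $\|w\|\le C\eps$ as long as $1+\Theta\le n$. The frame does not depend on $n$. The largest value of $n$ gives (ii). The choice $n=1+\Theta(t)$, together with \eqref{rough}, gives (i). Finally, \eqref{turn} and \eqref{D} imply $\Theta(t)\le C\delta t+C\delta(1+\Theta(t))$, and (iii) follows.
\end{proof}

\section{An example of circular motion}
\label{sec:4}

Chaplygin already described asymmetric dipoles, including one that travels on a circle, see \cite{MvH}. We show that any small perturbation of fixed shape that gives the dipole a net circulation produces such a motion. The rotations in Theorem \ref{thm:3} are therefore needed.

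\begin{theorem}
\label{thm:4}
Let $\varphi\in L^\infty$ vanish outside $B$, with $\int\varphi=2\pi$, and let $\omega_0=\omega_L+s\varphi$ with $s>0$ small. Let $X$, $\theta$, $T_*$ be given by Theorem \ref{thm:3} with $\delta=s\|\varphi\|$. Then, with constants depending on $\varphi$,
\begin{equation}
\label{angle}
|\theta(t)-st|\le Cs\,\big(1+t\,|\log s|^{-1/3}\big)\qquad\forall\,t\in[0,T_*)\;.
\end{equation}
The dipole makes at least $c\,s^{-1/4}/|\log s|$ complete turns before the time $T_*$. Moreover, uniformly for $\sigma$ in bounded subsets of $[0,\infty)$,
\begin{equation}
\label{circle}
\lim_{s\to0}s\,X(\sigma/s)=(\sin\sigma,\,1-\cos\sigma)\;.
\end{equation}
\end{theorem}

\begin{proof}
Since $|X(0)|\le Cs$, the set $B\setminus\Sigma(X(0)|1)$ has area $O(s)$, and $|\omega_0|\le Cs$ on it. So the initial term in \eqref{mass} is $O(s^2)$. As $A$ is now fixed, \eqref{mass} shows that the integral of $|\tom|$ outside $B$ is $O(s|\log s|^{-1/3})$ for all $t<T_*$. The total circulation is $2\pi s$, whence
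\begin{equation*}
\Gamma=2\pi s+O(s|\log s|^{-1/3})\;.
\end{equation*}
We use \eqref{fine}, where $\eta\le Cs^{3/4}$, and obtain
\begin{equation*}
\dot\theta=s+O(s|\log s|^{-1/3})+O(D_t)\;.
\end{equation*}
By \eqref{D} and Theorem \ref{thm:3}(iii), the integral of $D$ over $[0,t]$ is at most $Cs(1+st)$. This proves \eqref{angle}. The number of turns follows from the lower bound on $T_*$. Finally, for $t=O(1/s)$, Theorem \ref{thm:3}(i) and \eqref{angle} give $\dot X(t)=R_{st}\,e_1+O(|\log s|^{-1/3})$, and \eqref{circle} follows by integration.
\end{proof}

\begin{remark}
\label{rem:1}
At time $\pi/s$, the solution of Theorem \ref{thm:4} is $o(1)$-close in $L^2$ to a translate of $\omega_L(-\,\cdot)=-\omega_L$. The function $z\mapsto\|\omega_L+\omega_L(\cdot-z)\|_{L^2}$ is continuous and has a positive limit at infinity. It never vanishes, because the sum has impulse $4\pi$. It is therefore bounded away from zero. So the dipole is nonlinearly unstable modulo translations alone, even for smooth $\varphi$, and the oddness assumption cannot be dropped from Theorem \ref{thm:1}.
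\end{remark}

\begin{remark}
\label{rem:2}
Stability modulo rigid motions for all times remains undecided. By Theorem \ref{thm:3}, it can fail only along solutions that turn through a very large total angle. Our estimate allows the dipole to meet its whole wake at each turn, and allows the effects of these encounters to add up. We do not know whether they actually do, and we make no claim that the exponent $5/4$ is optimal.
\end{remark}

\end{document}
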